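\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hQ}{\widehat{\mathbb Q}}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Multiplication tables of every dimension]{An asymptotic formula for generalized multiplication tables of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

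\begin{abstract}
Let $A_{k+1}(N_1,\dots,N_{k+1})$ be the number of distinct products $n_1\cdots n_{k+1}$ with $n_j\le N_j$. We prove an asymptotic formula for this quantity for every $k\ge1$, when $\log N_j=(\log N)^{a_j}$ with arbitrary fixed positive exponents $a_j$. The power of $\log N$ is the value of a variational problem in $k$ variables. The power of $\log\log N$ is determined by its solution and by a persistence exponent for Brownian motion above a random wall. The leading factor is positive and quasi-periodic, and it is constant under an explicit incommensurability condition. The formula includes the shapes with $k\ge6$ for which Koukoulopoulos left the order of magnitude open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Multiplication tables with unequal sides}
Put
\[
A_{k+1}(N_1,\dots,N_{k+1})=|\{n_1\cdots n_{k+1}:n_j\le N_j\ (1\le j\le k+1)\}|.
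\]
Erd\H os \cite{Er} raised the problem of estimating $A_2(N,N)$. After work of Tenenbaum \cite{Te}, its order was found by Ford \cite{Fo}, and Koukoulopoulos \cite{K1} treated all dimensions:
\begin{equation}\label{cube}
A_{k+1}(N,\dots,N)\asymp_k\frac{N^{k+1}}{(\log N)^{Q(k/\log(k+1))}(\log\log N)^{3/2}},\qquad Q(u)=u\log u-u+1.
\end{equation}
In \cite{K2} Koukoulopoulos turned to unequal sides. He determined the order of $A_{k+1}$ uniformly in the sides when $k\le5$, and under an additional hypothesis when $k\ge6$. He also explained why his formula must fail without that hypothesis, and left open what should replace it.

A second problem is to pass from orders of magnitude to asymptotics. Green and Sawhney \cite{GS} recently did this for the permutation analogue of $A_2(N,N)$, and they announced the corresponding result for $A_2(N,N)$ itself. Other recent work concerns restricted prime factors \cite{Sc} and dimensions tending to infinity \cite{ST}.

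We solve both problems in every dimension for tables of any fixed \emph{shape}. By this we mean that real numbers $0=a_0<a_1\le\dots\le a_{k+1}$ are fixed and
\[
N_j=\exp\{(\log N)^{a_j}\}\qquad(1\le j\le k+1),\qquad N\to\infty.
\]

\subsection{Main results}
For $1\ge\theta_1\ge\dots\ge\theta_k\ge\theta_{k+1}=0$, define
\[
\lambda_{k+1}=1,\qquad \lambda_j=\bigl(1+\lambda_{j+1}^{1/\theta_j}\bigr)^{\theta_j}\quad(1\le j\le k),
\]
with $\lambda_j=1$ if $\theta_j=0$. Let $\delta$ be the maximum of
\[
\mathcal D(\theta_1,\dots,\theta_k)=\sum_{j=1}^k\bigl(a_j\theta_j-(a_j-a_{j-1})(\lambda_j-1)\bigr),
\]
and fix a point where it is attained. The indices $b$ with $\theta_b>\theta_{b+1}$ are called \emph{levels}. We list them as $b_1<\dots<b_r$ and put $b_0=0$. Let $j_0$ be the largest $j\le k$ with $a_j=a_1$. We shall see that $0<\theta_k\le\theta_1<1$, so that $b_r=k$, and that $j_0\le b_1$.

With $p_1=\lambda_1^{-1/\theta_1}$, let $\zeta$ be a random variable that equals $-\log p_1$ with probability $j_0p_1$ and equals $-\log(1-j_0p_1)$ otherwise. Set
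\[
\sigma=\frac{\sqrt{\operatorname{Var}\zeta}}{\E\zeta},\qquad
\nu=\begin{cases}0&\text{if }\lambda_1\E\zeta\ne j_0,\\
1&\text{if }\lambda_1\E\zeta=j_0\text{ and }j_0<b_1,\\
2&\text{if }\lambda_1\E\zeta=j_0\text{ and }j_0=b_1.\end{cases}
\]
Let $W$ and $B$ be independent standard Brownian motions. By Lemma~\ref{wall} there is an exponent $\gamma\in[\theta_1/2,1/2]$ such that
\[
\E\Bigl[\PP\bigl(W+\sigma B\ge-1\text{ on }[0,t]\bigm|W\bigr)^{\theta_1}\Bigr]\asymp t^{-\gamma}\qquad(t\ge1).
\]
Finally, put
\[
\kappa=\tfrac12\bigl(1+\theta_{b_1}+\dots+\theta_{b_{r-1}}\bigr)+\nu\gamma .
\]
We call a function on $\R^2$ \emph{positive quasi-periodic} if it is a continuous homomorphism into a torus followed by a continuous positive function.

\begin{thm}\label{main}
For every $k\ge1$ and every shape there is a positive quasi-periodic function $\Phi$ such that
\[
A_{k+1}(N_1,\dots,N_{k+1})=\bigl(\Phi(\log\log N,\log\log\log N)+o(1)\bigr)\frac{N_1\cdots N_{k+1}}{(\log N)^{\delta}(\log\log N)^{\kappa}}.
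\]
The function $\Phi$ is constant if, for each $g\in\{1,\dots,r\}$, the numbers
\[
\log\lambda_j\qquad\bigl(b_{g-1}<j\le\min\{b_g+1,k\},\ a_j>a_{j-1}\bigr)
\]
are not all integer multiples of one real number.
\end{thm}

Let $H^{(k+1)}(x,\mathbf y,\mathbf z)$ count the $n\le x$ that are divisible by a product $d_1\cdots d_k$ with $y_j<d_j\le z_j$.

\begin{thm}\label{mainH}
Suppose that $a_{k+1}>a_k$ and let $\mathbf N=(N_1,\dots,N_k)$. There is a positive quasi-periodic function $\Phi^*$, constant under the same condition, such that uniformly for $x\ge N_{k+1}$
\[
H^{(k+1)}(x,\mathbf N/2,\mathbf N)=\bigl(\Phi^*(\log\log N,\log\log\log N)+o(1)\bigr)\frac{x}{(\log N)^{\delta}(\log\log N)^{\kappa}}.
\]
\end{thm}

For equal sides we have $r=1$, $\nu=2$, $\sigma=0$ and $\gamma=1/2$. This gives the next statement, whose case $k=1$ is the formula announced in \cite{GS}.

\begin{cor}\label{cor}
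The ratio of the two sides of \eqref{cube} is $\Phi_k(\log\log N)+o(1)$, where $\Phi_k$ is continuous, positive and has period $k^{-1}\log(k+1)$.
\end{cor}

When $r=1$, the common value $\alpha$ of the $\theta_j$ is the limit of the parameter $\alpha$ of \cite{K2}, and $\delta=\sum_j(a_j-a_{j-1})Q((k-j+2)^\alpha)$ is the exponent found there. The new regime is $r\ge2$. For example, the shape $(1,1,1,1,1,a,a)$ with $a\ge56$ has levels $5$ and $6$, and $\kappa=(1+\theta_1)/2+2\gamma$.

Our estimates are not uniform in the shape, and we obtain no rate of convergence. We have no closed form for $\Phi$, nor for $\gamma$ when $\sigma>0$.

\subsection{Outline of the paper}
Section~\ref{sheur} motivates the exponents. Section~\ref{sred} replaces the primes by a Poisson process. Section~\ref{sent} proves the entropy inequality that allows us to dispense with the hypothesis of \cite{K2}. Section~\ref{swall} studies walks above a random wall. In Section~\ref{sub} we prove the upper bound and isolate the factorizations that matter. In Section~\ref{smom} we show that they behave like the leaves of a random tree, and in Section~\ref{send} we evaluate the probability that this tree survives.

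Several ideas come from earlier work. The barrier condition is due to Ford \cite{Fo}, and the obstruction responsible for $r\ge2$ was found in \cite[\S2.2]{K2}. From Green and Sawhney \cite{GS} we take the plan of tilting the measure, strengthening the barrier and proving a Poisson law in which the smallest and the largest primes contribute separate factors. The use of flags of subspaces and entropy is in the spirit of Ford, Green and Koukoulopoulos \cite{FGK}. Our tree is a lattice relative of Ruelle's cascades \cite{Ru}. Almost sure exponents for random walls were studied by Mallein and Mi\l o\'s \cite{MM}, and the proof of Lemma~\ref{limit} adapts the lower bound technique of Lasota and Szarek \cite{LS}.

\subsection{Notation}
We write
\[
T=\log\log N,\quad T_j=a_jT,\quad y_j=e^{T_j},\quad \mathbf y=(y_1,\dots,y_k),\quad \M=e^{-\delta T}T^{-\kappa},
\]
as well as $\theta=\theta_1$, $\vartheta_g=\theta_{b_g}$ and $G_g=\{b_{g-1}+1,\dots,b_g\}$. The numbers $T_0=0,T_1,\dots,T_k$ are the \emph{marks}, and the non-empty intervals $(T_{j-1},T_j]$ with $j\le k$ are the \emph{blocks}. The letters $C$ and $\eta$ stand for large and small positive constants that may change from line to line. All constants may depend on the shape, and $T$ is large in terms of all fixed parameters. We write $\Q[f]$ for the integral of $f$ against a measure $\Q$.

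We use the following classical facts. Increasing functions of independent variables are non-negatively correlated (Harris \cite{Ha}). Marginals of log-concave functions are log-concave (Pr\'ekopa \cite{Pr}). Both apply to Brownian paths by discretization. A centred walk with an exponential moment can be coupled to a Brownian motion so that their maximal distance up to time $n$ exceeds $C\log n+x$ with probability $O(e^{-\eta x})$ \cite{KMT}. The uniform empirical process, and the centred partial sums of a randomly permuted $0$--$1$ sequence with both frequencies bounded below, converge after scaling to Brownian bridges \cite[Theorems 16.4 and 24.1]{Bi}.

\section{Heuristic arguments}\label{sheur}

This section is not used in the proofs. Suppose that a square-free integer has $n_j$ prime factors in $(N_{j-1},N_j]$, and choose its factors $d_1,\dots,d_k$ one after another. A candidate for $d_j$ is close to $N_j$ with probability about $1/y_j$. At each step we may apply the union bound and then the inequality $\min\{1,x\}\le x^s$, valid for $0\le s\le1$. So the chance of success is at most about
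\[
\biggl(\frac1{y_1}\sum_{d_1}\Bigl(\frac1{y_2}\sum_{d_2}\cdots\Bigr)^{\theta_2/\theta_1}\biggr)^{\theta_1}=\prod_{j=1}^k\lambda_j^{n_j}y_j^{-\theta_j}.
\]
The mean value of the right-hand side is about $e^{-\mathcal DT}$, which explains $\delta$. Taking all $\theta_j$ equal amounts to counting complete factorizations only. A level $b<k$ signals that a typical entry of the table admits only boundedly many choices of $(d_1,\dots,d_b)$.

The $n_j$ must lie near a hyperplane, which costs $T^{-1/2}$. At a level $b<k$ the number of unused primes is prescribed up to $O(1)$. This costs $T^{-1/2}$ inside a bracket whose total exponent is $\theta_b$. Lastly, the logarithm of the number of ways to build the $j_0$ smallest factors from the primes below $e^{e^t}$, minus $j_0t$, is a random walk. If it has no drift, then Ford's barrier is felt at one or both of its ends. Its randomness comes partly from the integer and partly from the factorization, and only the second part is averaged inside the power $\theta_1$. This produces $T^{-\nu\gamma}$.

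\section{Reduction to a Poisson model}\label{sred}

Let $m_0$ be Mertens' constant. Cut $(-m_0,\infty)$ into consecutive intervals of lengths $1/2,1/3,1/5,\dots$, and let $p(t)$ be the prime whose interval contains $t$ (compare \cite{Ar}). The prime number theorem gives $\log p(t)=e^t+O(\exp(-\eta e^{t/2}))$.

Let $\Pi$ be a Poisson process of rate $1$ on $(0,T_k]$. The \emph{size} of $t\in\Pi$ is $\log p(t)$ if $t\le T_1/2$, and $e^t$ otherwise. A \emph{colouring} is a map $c:\Pi\to\{1,\dots,k+1\}$ with $t\le T_{c(t)}$; thus colour $j$ is \emph{available} up to time $T_j$. Let $\Sigma_j(c)$ be the total size of the points of colour $j$, and let $\Sigma=(\Sigma_1,\dots,\Sigma_k)$. For $\tau>0$ and a positive integer $\mathfrak s$, put
\[
\W=\bigcup_{d_1\cdots d_k\mid\mathfrak s}\Bigl((\log d_1,\dots,\log d_k)+\{\mathbf x\in[0,\infty)^k:x_1+\dots+x_k\le\tau\}\Bigr).
\]
We call $c$ a \emph{solution} if $\mathbf y-\Sigma(c)\in\W$. Write $\mathcal N=N_1\cdots N_{k+1}$ and $\mathfrak n=\mathfrak s\prod_{t\in\Pi}p(t)$. If $a_{k+1}>a_k$, let $\varpi=1$. Otherwise let
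\[
\varpi=\frac{e^{\gamma_0}y_k}{\log P}\,\one\bigl(P\ge P^+(\mathfrak n)\bigr),\qquad P=e^{-\tau}\mathcal N/\mathfrak n,
\]
where $\gamma_0$ is Euler's constant and $P^+$ denotes the largest prime factor.

\begin{prop}\label{model}
Let $\mathcal I(\tau,\mathfrak s)=\E[\varpi\one(\text{a solution exists})]$. There are a torus $\mathbb T$ and a continuous homomorphism $\phi:\R^2\to\mathbb T$, depending only on the shape, with the following properties.

{\rm(a)} We have $\mathcal I(\tau,\mathfrak s)\ll(1+\tau+\log\mathfrak s)^k\M$ for $\tau,\log\mathfrak s\le T^2$.

{\rm(b)} For fixed $\tau$ and $\mathfrak s$, the ratio $\mathcal I(\tau,\mathfrak s)/\M$ has a positive limit along every sequence $T\to\infty$ on which $\phi(T,\log T)$ converges.

The same holds if the simplex in the definition of $\W$ is replaced by $[0,\log2)^k$.
\end{prop}

\begin{proof}[Deduction of the asymptotic formulae]
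Call a quantity negligible if it is $O_A(e^{-AT})$ for all $A$. Let $\mathfrak s$ be random and independent of $\Pi$: it is the product of a Poisson number, with mean $1/(ip^i)$, of copies of each $p^i$ with $i\ge2$, and of a Poisson number, with mean $m_0$, of copies of $2$. Then $\E\mathfrak s^{1/3}<\infty$. Up to a negligible error in total variation, $\mathfrak n$ takes each value $n$ with $P^+(n)\le N_k$ with probability $n^{-1}\prod_{p\le N_k}(1-1/p)$.

Let $\ell(n)$ be the minimum of $\sum_{j\le k}\log(N_j/d_j)$ over $d_1\cdots d_k\mid n$ with $d_j\le N_j$. Then $n$ is in the table exactly when $n\le e^{-\ell(n)}\mathcal N$.

If $a_{k+1}>a_k$, we sort the integers by their $N_k$-smooth part $n'$, which determines $\ell(n)$. Those with $n'>\sqrt{\mathcal N}$ form a negligible proportion. For the others, the fundamental lemma of the sieve shows that $A_{k+1}/\mathcal N$ differs negligibly from $\E e^{-\ell(\mathfrak n)}$.

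If $a_{k+1}=a_k$, fix $a\in(0,a_k)$ larger than every $a_j<a_k$, and let $P_0=\exp\{(\log N)^a\}$. The integers with $P^+(n)<P_0$ form a negligible proportion. In any other entry $n=n'P$ with $P=P^+(n)$, the prime $P$ divides a factor on one of the longest sides, and by symmetry we may take this to be the last factor. So we must count the pairs with $P^+(n')\le N_k$ and
\[
\max\{P_0,P^+(n')\}\le P\le e^{-\ell(n')}\mathcal N/n'.
\]
We sum over $P$ by the prime number theorem and substitute $P=e^{-\tau}\mathcal N/n'$. The range $\tau>T^2$ is negligible. The condition $P\ge P_0$ can then be dropped, since this adds only $P_0$-smooth numbers $n'\ge\sqrt{N_k}$. In both cases, up to a negligible term,
\[
\frac{A_{k+1}}{\mathcal N}=(1+o(1))\int_0^{T^2}e^{-\tau}\,\E\bigl[\varpi\one(\ell(\mathfrak n)\le\tau,\ \log\mathfrak s\le T^2)\bigr]\,d\tau.
\]
The event $\ell(\mathfrak n)\le\tau$ agrees with the existence of a solution, unless $|\Pi|>T^2$, or a point lies within $\exp(-e^{\eta T})$ of a mark, or some $\mathbf y-\Sigma(c)$ lies that close to the boundary of one of the simplices. In the last case each colour $j\le k$ has a point above $T_1/2$, whose size has a bounded density. By the union bound, all three events are negligible.

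By Proposition~\ref{model} and dominated convergence, $A_{k+1}/(\mathcal N\M)$ has a positive limit whenever $\phi(T,\log T)$ converges. Interlacing two sequences shows that this limit depends only on the limit point, and a diagonal argument shows that the dependence is continuous. Since $\log T$ varies slowly, the limit points fill the torus $\overline{\phi(\R^2)}$. The formula of Theorem~\ref{main} follows by compactness. That of Theorem~\ref{mainH} follows in the same way from the last sentence of the proposition. The remaining claims are read off from $\mathbb T$ in Subsection~\ref{storus}.
\end{proof}

\section{The tilted measure and an entropy inequality}\label{sent}

\subsection{The maximizer}
Let $p_j=\lambda_j^{-1/\theta_j}\le1/2$, so that $1-p_j=(\lambda_{j+1}/\lambda_j)^{1/\theta_j}$. Let $\mathsf h(p)=-p\log p-(1-p)\log(1-p)$. If $\theta_1,\dots,\theta_{j-1}>0$, the chain rule gives
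\begin{equation}\label{deriv}
\frac{\partial\mathcal D}{\partial\theta_j}=\sum_{i\le j}(a_i-a_{i-1})\Bigl(1-\mathsf h(p_j)\lambda_i\prod_{i\le l<j}(1-p_l)\Bigr).
\end{equation}
For $\theta_j=0$ this is a right derivative, with $p_j=1/2$. Note that $\lambda_i\prod_{i\le l<j}(1-p_l)\le\lambda_j$, with equality if $\theta_j=1$. If $j$ were the first index with $\theta_j=0$, then \eqref{deriv} would be at least $a_j(1-\log2)>0$. If $j$ were the last index with $\theta_j=1$, it would equal $a_j(1-\mathsf h(p_j)/p_j)<0$. Hence $0<\theta_k\le\theta_1<1$.

Define a probability measure $\Q$ on coloured configurations as follows. The process $\Pi$ has rate $\lambda_i$ on $(T_{i-1},T_i]$. Each point of this interval is offered the colours $i,i+1,\dots$ in turn and accepts $j$ with probability $p_j$, where $p_{k+1}=1$. For $j\le k$, put
\[
S_j=\#\{\text{points accepting }j\}\log\frac1{p_j}+\#\{\text{points refusing }j\}\log\frac1{1-p_j}-T_j,
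\]
and let $U_j=S_1+\dots+S_j$ and $Z=\sum_j\theta_jS_j$. A point of $(T_{i-1},T_i]$ contributes $\log\lambda_i$ to $Z$, whatever its colour. Thus $Z$ is a function of $\Pi$, and for the laws of $\Pi$ we have
\begin{equation}\label{RN}
d\PP/d\Q=e^{-\delta T-Z}.
\end{equation}

Let $\Omega_j=\prod_{l<j}(1-p_l)$, $\omega_j=p_j\Omega_j$ and $\rho_j=\lambda_j/\Omega_j$, and put $\rho(t)=\rho_j$ on $(T_{j-1},T_j]$. An available colour $j$ has rate $\rho(t)\omega_j$. We have $\omega_{k+1}=\omega_k$ and, for $j<k$,
\[
\rho_{j+1}/\rho_j=(1-p_j)^{\theta_j-1}>1,\qquad \omega_{j+1}/\omega_j=\lambda_{j+1}^{1/\theta_j-1/\theta_{j+1}}\le1.
\]
In particular $\omega_j$ is constant on each $G_g$. The function $\mathsf e(x,y)=(x+y)\log(x+y)-x\log x-y\log y$ increases strictly in each positive variable. So the numbers $\mathsf e_j=\mathsf e(\omega_j,\Omega_{j+1})$ decrease strictly. By \eqref{deriv},
\[
\Q[S_j]=\int_0^{T_j}(\rho(t)\mathsf e_j-1)\,dt=-T\frac{\partial\mathcal D}{\partial\theta_j}.
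\]
Raising or lowering $\theta_1,\dots,\theta_j$ together shows that $\Q[U_j]\ge0$, with equality at every level. Call $j\ge1$ \emph{tight} if $\Q[U_j]=0$, and \emph{critical} if it is tight but not a level. If $j<k$ is tight, then $\Q[S_j]\le0\le\Q[S_{j+1}]$. As $\mathsf e_j>\mathsf e_{j+1}$, we obtain
\begin{equation}\label{gap}
T_j<T_{j+1}\quad\text{for every tight }j<k.
\end{equation}
Hence $j_0\le b_1$. A point of the first block contributes a copy of $\zeta$ to $U_{j_0}$, so $\nu>0$ exactly when $j_0$ is tight. For $t\le T_1$, let $U(t)$ be the contribution of the points of $(0,t]$ to $U_{j_0}$, minus $j_0t$.

\subsection{Chains of partitions}
A \emph{chain} is a left-continuous family $\pi=(\pi_t)_{0<t\le T_k}$ of partitions of $\{1,\dots,k+1\}$ that becomes finer as $t$ increases, and in which unavailable colours are singletons. For $j\le k$, let $t_j\le T_j$ be the last time at which $j$ is not the largest element of its part, with $t_j=0$ if there is no such time. Put $|\pi|=\sum t_j$ and $\dist(\pi,\pi')=\sum|t_j-t_j'|$. The \emph{$\pi$-image} of a colouring $c$ assigns to each $t\in\Pi$ the part of $\pi_t$ containing $c(t)$. With $\omega(\cdot)$ denoting the sum of the weights $\omega_j$ in a set, let
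\[
H(\pi,c)=\sum_{t\in\Pi}\log\frac{\omega(\text{part of $\pi_t$ containing }c(t))}{\omega_{c(t)}}-|\pi|.
\]

If $\{l:t_l\ge t\}=\{j+1,\dots,k\}$, then $\pi_t$ consists of $\{1\},\dots,\{j\}$ and one more part. So there is a unique chain $\pi^j$ with $t_l=0$ for $l\le j$ and $t_l=T_l$ otherwise. Likewise, for $0\le t\le T_1$ there is a unique chain $\pi^{[t]}$ with $t_l=t$ for $l\le j_0$ and $t_l=T_l$ otherwise. They satisfy
\begin{equation}\label{Hspecial}
H(\pi^j,c)=U_k-U_j,\qquad H(\pi^{[t]},c)=U_k-U_{j_0}+U(t).
\end{equation}
The \emph{extremal} chains are $\pi^0$, the $\pi^j$ with $j$ tight and, if $\nu>0$, all the $\pi^{[t]}$.

\begin{lemma}\label{entropy}
If $\pi$ has distance $d$ from the set of extremal chains, then $\Q[H(\pi,c)]\le-\eta d$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We first show that for $w\ge1$ and $F(x)=(x\log x-w\log w)/(x-w)$, the function $\log F(x)/\log x$ decreases strictly on $x>w$. Write $L=\log w$ and $x=we^s$. Then $F=L+f(s)$ with $f(s)=s/(1-e^{-s})$, and we need
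\[
(L+s)f'(s)<(L+f(s))\log(L+f(s)).
\]
For $L=0$ this holds because $\log f(s)=-\log\int_0^1e^{-su}du$ is strictly concave and vanishes at $0$. The right side grows faster in $L$ than the left, since $f'<1<f$. This proves the claim.

Let $l\le l'$ lie in the same $G_g$. There $1/p_i=1/p_{i+1}+1$, and the average of $\rho_l\mathsf e_l,\dots,\rho_l\mathsf e_{l'}$ is $x^{\vartheta_g-1}F(x)$, with $x=1/p_l$ and $w=1/p_{l'}-1$. Writing $\operatorname{av}$ for the average, we deduce that
\begin{equation}\label{mono}
\rho_l\operatorname{av}(\mathsf e_l,\dots,\mathsf e_{l'})\ge1\ \Longrightarrow\ \rho_i\operatorname{av}(\mathsf e_i,\dots,\mathsf e_{l'})>1\qquad(l<i\le l').
\end{equation}

\emph{Step 2.} Let $w_j(t)$ be the weight of the elements larger than $j$ in its part of $\pi_t$. Then
\[
\Q[H(\pi,c)]=\sum_{j\le k}\int_0^{t_j}\bigl(\rho(t)\mathsf e(\omega_j,w_j(t))-1\bigr)dt.
\]
Suppose that $j$ is the $i$-th largest element of $G_g$ with $t_j\ge t$. Above $j$, its part contains at most $i-1$ such elements. It contains in addition either one more element of $G_g$ or some colours exceeding $b_g$. As $\omega_j\le\Omega_{b_g+1}$, we get $w_j(t)\le(i-1)\omega_j+\Omega_{b_g+1}$, and so $\mathsf e(\omega_j,w_j(t))\le\mathsf e_{b_g+1-i}$. Let $(t_l')$ be the increasing rearrangement of $(t_l)$ within each $G_g$. Then $t_l'\le T_l$ and
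\begin{equation}\label{sorted}
\Q[H(\pi,c)]\le\sum_gJ_g,\qquad J_g=\sum_{l\in G_g}\int_0^{t_l'}(\rho(t)\mathsf e_l-1)\,dt.
\end{equation}

\emph{Step 3.} We maximize $J_g$ over non-decreasing sequences with $0\le t_l'\le T_l$. At a maximum, consider a \emph{cluster}, that is, a maximal set $\{l,\dots,l'\}$ of indices sharing a value $t>0$. Let $\bar{\mathsf e}$ be the average of its $\mathsf e_i$. Lowering the cluster shows that $\rho(t)\bar{\mathsf e}\ge1$.

If $t$ is a mark, then $T_i=t$ for all members $i$. Otherwise we could increase $J_g$ by raising the members with $T_i>t$. When these are all the members, this follows from $\rho(t+)>\rho(t)$. When they are not, it follows from $\rho(t)\le\rho_l$ and \eqref{mono}.

If $t$ is interior to a block, then $\rho(t)\bar{\mathsf e}=1$. Since $\mathsf e_i$ decreases strictly, no other cluster lies in that block. So the cluster can slide to either end of the block without changing $J_g$. By the previous paragraph, all its $T_i$ equal the right end, and the left end is $0$. Thus $g=1$ and $l'=j_0$. Also $l=1$, since otherwise raising $t'_{l-1}$ from $0$ would increase $J_1$. In particular $j_0$ is tight.

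Apart from this sliding cluster, a maximum therefore has $t_l'=0$ for $l\le j$ and $t_l'=T_l$ for $l>j$, for some $j\in[b_{g-1},b_g]$. Then $J_g=-\Q[U_j]$. So $\max J_g=0$, and $j$ is zero or tight.

\emph{Step 4.} It follows that $\Q[H(\pi,c)]\le0$. If equality holds, then $t_l=t_l'$ for all $l$, by Step 3, \eqref{gap} and $t_l\le T_l$. Moreover, if $t_{b_g}>0$, then equality in \eqref{sorted} forces the part of $b_g$ to contain all larger colours for small $t$. Thus $t_l>0$, and so $t_l=T_l$, for all $l>b_g$. Hence $\pi$ is extremal.

Finally, after dividing times by $T$, the chains form finitely many fixed compact polytopes on each of which $\Q[H]/T$ is affine. A non-positive affine function on a polytope is either bounded away from $0$ or at most $-\eta$ times the distance to its zero set. The lemma follows.
\end{proof}

\section{Walks above a random wall}\label{swall}

\subsection{Brownian estimates}
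Let $X=W+\sigma B$. For an event or a non-negative variable $f$, put $\|f\|=\E[\E(f|W)^\theta]$. This is subadditive, and it is multiplicative for functions of the increments on disjoint time intervals. Two applications of Harris' inequality give $\|fg\|\ge\|f\|\,\|g\|$ for increasing functions of $X$.

Let $\mu$ be a finite measure on $[0,\infty)$ and let $f_t=\mu\{x:x+X\ge0\text{ on }[0,t]\}$. Uniformly in $\mu$, $t$ and $A\ge1$, we have
\begin{equation}\label{B12}
\|f_{t/2}\|\ll\|f_t\one(X_t\ge\sqrt t)\|,\qquad \|f_t\one(|W_t|+|B_t|>A\sqrt t)\|\ll e^{-A}\|f_t\|.
\end{equation}
For the first bound, intersect with the increasing event that $X\ge\sqrt t$ on $[t/2,t]$. For the second, note that for some $i\ge0$ an increment over $[2^{-i-1}t,2^{-i}t]$ must exceed $\eta A2^{-i/4}\sqrt t$ in absolute value. This contributes $\ll\exp(-\eta A^22^{i/2})\|f_{2^{-i-1}t}\|$, and $\|f_{2^{-i-1}t}\|\le C^{i+1}\|f_t\|$ by the first bound.

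\begin{lemma}\label{wall}
{\rm(a)} There is $\gamma\in[\theta/2,1/2]$ with $\|X\ge-x\text{ on }[0,t]\|\asymp\min\{1,x^2/t\}^\gamma$.

{\rm(b)} Fix $A>0$, and for $h\ge1$ let $\mathcal C(h)$ be the event that $X_s\ge-h-As^{1/3}$ for all $s\le t$. Then $\|\mathcal C(h)\|\ll h^Ct^{-\gamma}$, and for $s_1\ge1$
\[
\bigl\|\mathcal C(h)\cap\{X_s<h+As^{1/3}\text{ for some }s\in[s_1,t]\}\bigr\|\ll_h s_1^{-\eta}t^{-\gamma}.
\]
\end{lemma}

\begin{proof}
(a) Let $u(t)$ be the quantity for $x=1$. By scaling, the general one is $u(t/x^2)$. Restart the process at time $s$. The first bound in \eqref{B12} gives $u(st)\gg u(s)u(t)$ for $s,t\ge1$, and also $u(t/n^2)\ll n^Cu(t)$. The second then gives $u(st)\ll\sum_ne^{-\eta n}n^Cu(s)u(t)$. Fekete's lemma, applied to constant multiples of $u$, yields $u(t)\asymp t^{-\gamma}$. The range of $\gamma$ follows from $\PP(E)\le\|E\|\le\PP(E)^\theta$.

(b) By two applications of Pr\'ekopa's theorem, $\Theta(b)=\log\|X\ge b\text{ on }[0,t]\|$ is a concave function of the barrier $b$. If $b\le-1$, then raising $b$ by $2^{i/2}$ on $[2^i,2^{i+1})$ lowers $\Theta$ by $O(1)$, by Harris' inequality. Let $f\ge0$ vanish on $[0,1)$, and suppose that $\epsilon=\sum_i2^{-i/2}\sup_{[2^i,2^{i+1})}f\le1$. Concavity gives
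\[
\Theta(b+f)\ge\Theta(b)-C\epsilon,\qquad \Theta(b-f)\le2\Theta(b)-\Theta(b+f)\le\Theta(b)+C\epsilon.
\]
The first claim follows on taking $b=-h-C$ and $f=As^{1/3}\one(s\ge C')$. For the second, take $b=-h-As^{1/3}$ and $f=-2b\one(s\ge s_1)$, so that $\epsilon\ll_hs_1^{-1/6}$. Let $P\ge P'$ be the probabilities, given $W$, of staying above $b$ and $b+f$. We have $P-P'\le\theta^{-1}(P^\theta-P'^\theta)P^{1-\theta}$. H\"older's inequality now gives $\E(P-P')^\theta\ll\epsilon^\theta\E P^\theta$.
\end{proof}

Given $W$, let $\mu^t$ be the distribution at time $t$ of the process started from $\mu$ and killed when it becomes negative. Let $\mu_t$ be its image under division by $\sqrt t$. We write $|\mu|$ for the total variation and $\bar\mu=\mu/|\mu|$, and we give probability measures the bounded Lipschitz metric.

\begin{lemma}\label{limit}
Let $f$ be bounded and Lipschitz, let $\xi\in\R$, and let $\mu$ have finite support. Then
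\[
\A_t(\mu)=t^\gamma\,\E\bigl[|\mu_t|^{\theta+i\xi}f(\bar\mu_t,W_t/\sqrt t)\bigr]
\]
converges as $t\to\infty$.
\end{lemma}

\begin{proof}
If $\sigma=0$, then $|\mu_t|$ is a step function of $\min_{[0,t]}W$, and $\bar\mu_t$ is within $o(1)$ of the point mass at $W_t/\sqrt t$. The claim then follows from the reflection principle. Assume that $\sigma>0$.

\emph{Step 1: compactness.} Put $[\mu]_q=\int(1+x)^{q/\theta}d|\mu|$, and let $\mathscr K_A$ be the weakly compact set of measures with $[\mu]_4\le A$. Lemma~\ref{wall}(a) and a dyadic decomposition give
\begin{equation}\label{holder}
|\A_t(\mu)-\A_t(\mu')|\ll t^\gamma\E|\mu_t-\mu'_t|^\theta\ll[\mu-\mu']_2^\theta.
\end{equation}
Let $\mathscr M$ be the class of measures that have all moments finite and are not concentrated at $0$. For $\mu\in\mathscr M$ and $s\ge s_0(\mu)$, \eqref{B12} gives
\begin{equation}\label{tight}
\E[\mu_s]_4^\theta\ll\E|\mu_s|^\theta\ll\E\,\mu_s([1,\infty))^\theta,
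\end{equation}
with constants independent of $\mu$. Restarting at time $s$, we find that
\begin{equation}\label{markov}
\A_{s(u+1)}(\mu)=s^\gamma\E\A_u(\mu_s)+o(1)\qquad(u\to\infty),
\end{equation}
uniformly in $s\ge1$. The error comes from the scaling factor $\sqrt{u/(u+1)}$ and the offset $W_s/\sqrt{su}$, both of which are controlled by \eqref{B12}. For $s=1$ it is uniform on $\mathscr K_A$.

For almost every $W$, the killed law at time $1$ is continuous in total variation as a function of the starting point $x\ge0$, because of the Gaussian smoothing by $B$; it vanishes at $x=0$. So \eqref{holder} and \eqref{markov} with $s=1$ show that the $\A_t$ are asymptotically equicontinuous on each $\mathscr K_A$. Choose $u_n\to\infty$ such that $\A_{u_n}\to\HH$ uniformly on every $\mathscr K_A$, and such that the functionals for $f=1$, $\xi=0$ converge to some $\HH_0$. Then $|\HH|\ll\HH_0$ and $\HH_0>0$ on $\mathscr M$.

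Write $\sqrt s\cdot\mu$ for the dilate of $\mu$ by $\sqrt s$. The functional $\HH^{(s)}(\mu)=s^{-\gamma}\HH(\sqrt s\cdot\mu)$ is the limit of $\A_{u_n/s}$. So these functionals are equicontinuous on $\mathscr K_A$, and $\HH_0^{(s)}\ll_s\HH_0$ by \eqref{B12}. Applying \eqref{markov} at time $1$ to each of them gives
\begin{equation}\label{harm}
\HH(\mu)=\E\HH(\mu^s)\qquad(s>0).
\end{equation}
The same identity holds for $\HH_0$ and its dilates.

\emph{Step 2: one state is accessible from everywhere.} Let $\mathsf R$ be the law with density $\sigma^{-2}xe^{-x^2/2\sigma^2}$. Fix a large $A_0$. Let $E_s(\epsilon)$ be the event that $\bar\mu_s\in\mathscr K_{A_0}$, that $\bar\mu_s$ is within $\epsilon$ of $\mathsf R$, and that $|\mu_s|^{i\xi}$ is within $\epsilon$ of $1$. We claim that for small $\epsilon>0$
\begin{equation}\label{access}
\liminf_{s\to\infty}\E\bigl[\HH_0(\mu^s)\one_{E_s(\epsilon)}\bigr]\ge p_\epsilon\HH_0(\mu)\qquad(\mu\in\mathscr M),
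\end{equation}
with $p_\epsilon>0$ independent of $\mu$.

Let $\mathscr K$ be the compact set of probability measures in $\mathscr K_A$ that give mass at least $1/A$ to $[1,\infty)$. For a large fixed $A$, relations \eqref{holder}, \eqref{tight} and \eqref{harm} show that $s^\gamma\E[|\mu_s|^\theta\one(\bar\mu_s\in\mathscr K)]\gg\HH_0(\mu)$ for large $s$. Also $\HH_0(\mu^s)\gg s^\gamma|\mu_s|^\theta$ on $E_s(\epsilon)$. By restarting, it suffices to find a large $S$ such that, from every $\mu\in\mathscr K$, we reach at time $S$ a neighbourhood of $\mathsf R$, with $|\mu_S|^{i\xi}$ near any prescribed value in $e^{i\xi\R}$, with probability bounded below.

Replace $W$ by the path that goes linearly from $0$ to $-\ell$ and back during $[0,1]$ and then stays at $0$. By the reflection principle, $\bar\mu_S\to\mathsf R$ within $\mathscr K_{A_0}$ and $|\mu_S|\sim CS^{-1/2}\int x\,d\mu^1$, uniformly for $\mu\in\mathscr K$ and bounded $\ell$. The last integral is continuous and positive, and it tends to $0$ uniformly as $\ell\to\infty$. So for one large $S$ every prescribed phase is attained with a bounded $\ell$. By compactness and continuity, all paths in a tube of fixed small width about this one also serve. Such a tube has probability bounded below, which proves \eqref{access}.

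\emph{Step 3: uniqueness.} Let $g$ be the real or imaginary part of $\HH/\HH_0$, or one of the ratios $\HH_0^{(u)}/\HH_0$. It is bounded on $\mathscr M$. By \eqref{harm}, $g(\mu)$ is the mean of $g(\mu^s)$ under the probability measure $\HH_0(\mu^s)\HH_0(\mu)^{-1}d\PP$. On $E_s(\epsilon)$, equicontinuity shows that $g(\mu^s)$ is within $\epsilon'$ of $g_s=g(\sqrt s\cdot\mathsf R)$, where $\epsilon'\to0$ with $\epsilon$. Choose $\mu$ with $g(\mu)>\sup g-\epsilon p_\epsilon$. Then \eqref{access} gives $g_s\ge\sup g-2\epsilon-\epsilon'$ for all large $s$. Similarly $g_s\le\inf g+2\epsilon+\epsilon'$. Hence $g$ is constant.

Thus $\HH$ is a multiple of $\HH_0$, and $\HH_0^{(s)}=C(s)\HH_0$. The function $C(s)$ is multiplicative, and it is bounded by Lemma~\ref{wall}(a), so it equals $1$. Therefore $s^\gamma\E\HH(\mu_s)=\E\HH(\mu^s)=\HH(\mu)$. Now take $u=u_n$ in \eqref{markov}. By \eqref{holder}, \eqref{tight} and the inequality $[\mu]_2^2\le|\mu|[\mu]_4$, we may replace $\A_{u_n}$ by $\HH$ with an error that tends to $0$ uniformly for large $s$. Hence $\A_t(\mu)\to\HH(\mu)$.
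\end{proof}

\subsection{Transfer to the walk}
Suppose that $\nu>0$. Attach independent copies of $\zeta$ to a Poisson process $\Pi'$ of rate $\lambda_1$ on $(0,\infty)$. Let $\pm R(s)$, with either sign, be their sum up to time $s$ minus $j_0s$. We now form $\|\cdot\|$ by conditioning on $\Pi'$. Barriers are imposed at the points of a grid with gaps in $[1,3]$, up to time $n$.

\begin{lemma}\label{walk}
Let $\mathcal B(h)=\{R(s)\ge-h-s^{1/3}\}$ and $\mathcal B^+(K)=\{R(s)\ge s^{1/3}-K\}$.

{\rm(a)} We have $\|\mathcal B(h)\|\ll h^Cn^{-\gamma}$ for $h\ge1$.

{\rm(b)} For fixed $h$, $\lim_{K\to\infty}\limsup_{n\to\infty}n^\gamma\|\mathcal B(h)\setminus\mathcal B^+(K)\|=0$.

{\rm(c)} Fix $K$ and use the integer grid. Start $R$ at a fixed integer time from a finitely supported measure, and kill it below $s^{1/3}-K$. Let $\mu_n$ be the resulting distribution of $R(n)/\sqrt n$ given $\Pi'$, and let $w_n=(|\Pi'\cap(0,n]|-\lambda_1n)/\sqrt n$. Let $\chi$ be a continuous homomorphism from $\R$ to a torus. Then the law of $(\bar\mu_n,w_n,\chi(\log|\mu_n|))$ under $n^\gamma|\mu_n|^\theta d\PP$ converges weakly to a finite measure. If the walk starts from $0$ at time $0$ and $K$ is large, the limit gives positive mass to the measures not concentrated at $0$.
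\end{lemma}

\begin{proof}
On $(0,1]$ and on each $(2^i,2^{i+1}]$ separately, use \cite{KMT} to couple $\Pi'$ with $W$ and, independently, the sequence of copies of $\zeta$ with $B$. We condition on $(\Pi',W)$, which changes neither meaning of $\|\cdot\|$. Multiply $X$ by the constant that matches its variance to that of $R$. Let $\Delta_i$ be the largest discrepancy between their increments in the $i$-th interval, plus the largest oscillation of $X$ there over a time $3$. Replacing the number of points by its mean in the argument of $B$ causes an error of order $2^{i/4}$, with stretched exponential tails. So $\PP(\Delta_i>x)\ll e^{-x^\eta}$ for $x\ge2^{i/3}$. With $\Delta=\sum_i\Delta_i\one(\Delta_i>2^{i/3})$, we have
\[
|R(s)-X(s')|\ll1+\Delta+s^{1/3}\qquad(|s-s'|\le3).
\]

If the largest term of $\Delta$ lies in $[x,2x)$, then $\Delta\ll x^2$, and some $\Delta_i\ge x$ occurs before time $s_0=16x^3$. Restart at $s_0$, sum over the integer part of $X(s_0)$, and use Lemma~\ref{wall}(b); if $s_0>n/2$ the tail bound alone suffices. Summing over dyadic $x$ gives
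\begin{equation}\label{coupling}
\|\mathcal C(h+C\Delta)\cap\{\Delta>\Delta_*\}\|\ll h^Ce^{-\Delta_*^\eta}n^{-\gamma}\qquad(\Delta_*\ge1).
\end{equation}
So we may assume that $\Delta$ is bounded. Parts (a) and (b) then follow from Lemma~\ref{wall}(b), since on $\mathcal B(h)$ the stronger barrier can fail only when $2s^{1/3}\ge K-h$.

For (c), run $R$ up to a large fixed time $s_1$, and continue with the increments of $X$ and the barrier $0$. By \eqref{coupling} and Lemma~\ref{wall}(b), this changes the survival event by a set of norm at most $\epsilon n^{-\gamma}$, where $\epsilon\to0$ as $s_1\to\infty$. Outside such a set it changes the endpoint by $o(\sqrt n)$. For the modified process, Lemma~\ref{limit} and dominated convergence give convergence against every product of a Lipschitz function and a character, and \eqref{B12} gives tightness. The first inequality in \eqref{holder} transfers both conclusions to $R$.

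Finally, $\|X\ge-1\text{ on }[0,n],\ X_n\ge\sqrt n\|\gg n^{-\gamma}$. Removing the two small events above leaves a subset of $\mathcal B^+(K)\cap\{R(n)\ge\sqrt n/2\}$ when $K$ is large. This proves the last claim.
\end{proof}

\section{The upper bound}\label{sub}

\subsection{Good colourings}
Cut each block into \emph{cells} by taking unit steps from both ends, leaving a central cell of length in $[1,3)$. The endpoints form the \emph{grid}. Let $\G$ record the number of points in each cell. We label the points of each cell at random and regard colourings as functions of the labels. Given $\G$, the positions are independent and uniform in their cells. Write $c_{\le j}=\min\{c,j+1\}$. For any set $E$ of such partial colourings,
\begin{equation}\label{count}
|E|/(y_1\cdots y_j)=\Q[e^{U_j}\one_E\mid\G].
\end{equation}

Let $K(c)$ be the least integer $K\ge2$ such that, in every interval $I$ between grid points, the number of points of each colour differs from its $\Q$-mean by at most
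\[
K+|I|^{2/3}+\dist(I,\text{marks})^{1/6}.
\]
If $K(c)\le K$, the points below a grid point $t$ have total size $\ll(K+\dist(t,\text{marks}))e^t$. Hence $\Sigma_j(c)\ge y_j/2$ is possible only if colour $j$ occurs above $T_j-\log K-O(1)$, and then $\Sigma_j(c)$ has density $O(K/y_j)$. So for $V\le y_1/2$,
\begin{equation}\label{hit}
\PP\bigl(|y_l-\Sigma_l(c)|\le V\text{ for all }l\le j\bigm|\G\bigr)\ll(VK)^j/(y_1\cdots y_j).
\end{equation}
The same argument gives $\varpi\ll K$, because $\log P<y_k/2$ forces the total size to exceed $y_k$.

If $\nu>0$, define at the grid points $t\le T_1$
\[
(R(t),s(t))=\begin{cases}(-U(t),\,t)&\text{if $\nu=2$ and }t\le T_1/2,\\ (U_{j_0}-U(t),\,T_1-t)&\text{otherwise.}\end{cases}
\]
As a function of $s$, this consists of $\nu$ independent walks of the kind in Lemma~\ref{walk}. Let $h(c)$ be the least integer $h\ge1$ with $R\ge-h-s^{1/3}$ everywhere. Let $\mathcal E_h$ be the event that this inequality holds whenever $s\le T_1/4$. If $\nu=0$, all conditions on $R$ are void. Fix a large $C_0$ and put
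\[
q=\sum_{h\ge1}h^{-C_0}\Q(\mathcal E_h\mid\G).
\]
Lemma~\ref{walk}(a) gives $\Q[q^\theta]\ll T^{-\nu\gamma}$. Let $q_g=T^{-1/2}$ for $g<r$ and $q_r=1$, except that $q_1$ is further multiplied by $q$. Put $\widetilde U_g=U_{b_g}+\log(q_1\cdots q_g)$.

If $\G$ admits a colouring with $K(c)\le K$, then for every unit interval $I$
\begin{equation}\label{local}
\Q(\mathcal E_h,\ U_{b_1}\in I\mid\G)\ll(Kh)^Cq_1,\qquad \Q(U_{b_g}\in I\mid\G,c_{\le b_{g-1}})\ll K^Cq_g\quad(g\ge2).
\end{equation}
Indeed, for $g<r$ each point in the middle half of the block ending at $T_{b_g}$ contributes an independent variable with two distinct values. There are $\gg T$ such points unless $K\gg T$, and they do not affect $\mathcal E_h$.

We call $c$ \emph{$K$-admissible} if it has the following properties.
\begin{enumerate}
\item[(i)] The colours $j\le k$ sharing a value of $T_j$ occur in the order of their last points, where points are ordered by cell and label.
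\item[(ii)] $R\ge s^{1/3}-K$ at all grid points of $[0,T_1]$.
\item[(iii)] $U_j\ge T^{1/3}-K$ for every critical $j\ne j_0$.
\end{enumerate}
It is \emph{$K$-good} if moreover $K(c)\le K$ and $|\widetilde U_g|\le K$ for all $g$. These notions depend only on $\G$ and $c$. Define
\[
d\hQ=T^{r/2+\nu\gamma}q^{\theta-1}\Bigl(\sum_{h\ge1}h^{-C_0}\one_{\mathcal E_h}\Bigr)\prod_{g=1}^r(1+\widetilde U_g^2)^{-1}\,d\Q.
\]

\begin{lemma}\label{hat}
The measure $\hQ$ has bounded mass, and $\hQ(K(c)\ge K)\ll e^{-K^\eta}$. For critical $j\ne j_0$, we have $\hQ(|U_j|\le T^{1/3})=o(1)$. For fixed $h$,
\[
\lim_{K\to\infty}\limsup_{T\to\infty}\hQ\bigl(h(c)\le h\text{ and {\rm(ii)} fails}\bigr)=0.
\]
\end{lemma}

\begin{proof}
For each tight $j$, choose an interval of cells of length $\asymp T$ in the middle half of the block ending at $T_j$. By \eqref{gap}, its points do not affect $q$, the events $\mathcal E_h$, or $U_i$ for tight $i<j$. Given everything else, they place $U_j$ in a unit interval with probability $O(T^{-1/2})$. Integrating over these intervals from the top down, we gain $T^{-1/2}$ at each level. So the mass is $\ll T^{\nu\gamma}\Q[q^\theta]\ll1$. The condition $|U_j|\le T^{1/3}$ gains a further $T^{-1/6}$.

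For the last claim, let $F\subset\mathcal E_h$ be the event that a specified one of the $\nu$ walks stays above $-h-s^{1/3}$ and violates (ii). The intervals at the levels can be chosen not to affect $F$; if $\nu=2$, we take the first one in the range of the other walk. Since $\Q(F|\G)\le h^{C_0}q$, we get $\hQ(F)\ll_hT^{\nu\gamma}\Q[\Q(F|\G)^\theta]$, and Lemma~\ref{walk} applies.

Adding or deleting $n$ points changes $R$ and each $U_j$ by $O(n)$. It therefore changes $q$ and $d\hQ/d\Q$ by factors of at most $(2+n)^C$. Let $F$ be an event depending only on the $n$ coloured points in an interval $I$. Comparing with the configuration in which they are deleted gives
\[
\hQ(F)\ll(2+|I|)^C\Q[(2+n)^C\one_F].
\]
A Poisson deviation of size $x\ge|I|^{2/3}$ has probability $\ll\exp(-\eta\sqrt x)$. Summing over $I$ gives the bound for $K(c)$.
\end{proof}

\subsection{Most entries have a good solution}

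\begin{prop}\label{upper}
Proposition~\ref{model}{\rm(a)} holds. The probability that $\G$ admits a $K$-good colouring is $O_K(\M)$. For fixed $\W$,
\[
\lim_{K\to\infty}\limsup_{T\to\infty}\M^{-1}\E\bigl[\varpi\one(\text{there is a solution, but no $K$-good one})\bigr]=0.
\]
\end{prop}

\begin{proof}
We suppress the factor $V^k$, where $V=1+\tau+\log\mathfrak s$. Divide the colourings into classes according to $K'=K(c)$, $h=h(c)$ and $v_g=\lfloor\widetilde U_g\rfloor$. Put $v_0=0$ and $\alpha_g=\vartheta_g-\vartheta_{g+1}$, where $\vartheta_0=1$ and $\vartheta_{r+1}=0$. The numbers $\alpha_0,\dots,\alpha_r$ are positive and sum to $1$. A class is non-empty only if
\begin{equation}\label{Zclass}
e^{-Z}\asymp e^{-\sum\alpha_gv_g}\prod_gq_g^{\vartheta_g}.
\end{equation}
Given $q$, this has $\Q$-probability $O(T^{-1/2})$. By \eqref{RN}, its $\PP$-probability is $\ll\M e^{-\sum\alpha_gv_g}$. This proves the second claim.

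Let $E$ be a set of pairs $(\G,c)$. We show that the probability of a solution lying in both $E$ and the class is $\ll\M(K'h)^C$ times each of
\begin{equation}\label{three}
e^{-\eta|\mathbf v|},\qquad e^{C|\mathbf v|}\,\hQ(E\cap\{K(c)=K'\}),\qquad e^{C|\mathbf v|-h}.
\end{equation}

For the first bound, sum \eqref{hit} over the restrictions $c_{\le b_g}$ of members of the class. By \eqref{count} and \eqref{local}, the probability given $\G$ is $\ll(K'h)^Ce^{v_g}$. This is trivially true for $g=0$ too, and $\min_gv_g-\sum\alpha_gv_g\le-\eta|\mathbf v|$.

For the second, sum \eqref{hit} over complete colourings. By \eqref{RN}, \eqref{count} and \eqref{Zclass}, any subset $E'$ of the class satisfies
\begin{equation}\label{first}
\frac{\E\,\#\{c:(\G,c)\in E'\}}{y_1\cdots y_k}=e^{-\delta T}\Q[e^{U_k-Z}\one_{E'}]=\M h^{O(1)}e^{O(1+|\mathbf v|)}\hQ(E').
\end{equation}

For the third, we may assume that $h\ge2$. Then $R(t)<1-h-s^{1/3}$ at some grid point $t$, where $s=s(t)$. Consider the restriction of $c_{\le j_0}$ to $(t,T_1]$. Its $j_0$ sums must be within $O(V(K'+s)e^t)$ of $y_1$. As in \eqref{hit}, this has probability $\ll(K'+s)^Ce^{-j_0(T_1-t)}$. As in \eqref{count}, the number of restrictions times $e^{-j_0(T_1-t)}$ is the integral of $e^{U_{j_0}-U(t)}$ over them, against $\Q(\cdot|\G)$. If $R(t)=U_{j_0}-U(t)$, the integral is $\ll\exp(-h-s^{1/3})$. Otherwise the integrand is
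\[
e^{U_{b_1}+R(t)}\ll q_1^{-1}\exp(v_1-h-s^{1/3}).
\]
There are only $O(K'+s)$ points below $t$ in this case, so \eqref{local} shows that the restrictions have probability $\ll(K'h+s)^Cq_1$. Summing over $t$ gives the third bound.

Take a geometric mean of \eqref{three}, with small weights on the last two terms, and use Lemma~\ref{hat} and $\varpi\ll K'$. The class contributes
\[
\ll\M\exp\bigl(-\eta(|\mathbf v|+h+K'^\eta)\bigr)\hQ(E)^\eta.
\]
This proves Proposition~\ref{model}(a), and it reduces the last claim to finitely many classes. For these, Lemma~\ref{hat} disposes of the solutions that violate (ii) or have $|U_j|\le T^{1/3}$ for a critical $j\ne j_0$. By \eqref{count} and \eqref{hit}, a solution with $U_j<-T^{1/3}$ exists with probability $\ll\exp(-T^{1/3})$ given $\G$. Finally, $\W$ is symmetric in the coordinates, so any solution can be made to satisfy (i) by permuting colours.
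\end{proof}

\begin{rk}\label{other}
The first two bounds in \eqref{three} use nothing about solutions except \eqref{hit}, and $K$-admissible colourings have $h(c)\le K$. So for any notion of solution that obeys \eqref{hit} at the levels, a $K$-admissible solution that is not $K$-good exists with probability $\ll e^{-K^\eta}\M$.
\end{rk}

\section{The method of moments}\label{smom}

In this section we fix $\W$ and $K$, and all constants may depend on them. We condition on a value of $\G$ that admits a good colouring. All estimates are uniform in $\G$. Since $\mathcal E_h$ is certain for $h\ge CT$, we have $q\ge T^{-C}$. Thus good colourings have $U_{b_g}=O(\log T)$.

\subsection{Counting good colourings}

\begin{lemma}\label{counting}
Let $\pi$ be a chain with all $t_j$ on the grid, and let $g\in\{0,\dots,r\}$ minimize $d=\dist(\pi,\pi^{b_g})$. Every good $c$ satisfies
\begin{equation}\label{Hbound}
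H(\pi,c)\le U_k-U_{b_g}-\eta d^{1/3}+O(1).
\end{equation}
The number of good $c$ with a given $\pi$-image is $\ll\exp(|\pi|-\eta d^{1/3})$. If a condition $F$ is imposed on the colours of $n$ given points, this bound may be multiplied by $(2+n)^C\Q(F\mid\G,\pi\text{-image})$.
\end{lemma}

\begin{proof}
Let $\pi^*$ be a nearest extremal chain with times on the grid, and let $d^*$ be its distance from $\pi$. Put $s=s(t)$ if $\pi^*=\pi^{[t]}$ and $\nu>0$, and $s=0$ otherwise. The two chains differ only on $O(1)$ intervals of length at most $d^*$, lying within $s+d^*$ of the marks. Lemma~\ref{entropy} and the bound $K(c)\le K$ give
\[
H(\pi,c)\le H(\pi^*,c)-\eta d^*+O(1+s^{1/6}).
\]
Now use \eqref{Hspecial}. If $\pi^*=\pi^j$ with $j\ne j_0$ critical, then $H(\pi^*,c)\le U_k-T^{1/3}+K$ by (iii). If $\pi^*=\pi^{[t]}$ and $\nu>0$, then $H(\pi^*,c)$ is $U_k-U_{b_1}-R(t)$ or $U_k-R(t)$, and $\pi^*$ is within $O(s)$ of $\pi^{b_1}$ or $\pi^0$ respectively; here we apply (ii). In the remaining case $\pi^*$ is itself some $\pi^{b_i}$. So \eqref{Hbound} holds for some index in place of $g$. If that index is not $g$, then its distance is $\gg T$, and \eqref{Hbound} holds for $g$ as well.

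The number to be estimated is $e^{|\pi|}\Q[e^{H(\pi,c)}\one_{\rm good}\one_F\mid\G,\pi\text{-image}]$, and good colourings have $e^{U_k-U_{b_g}}\ll\prod_{i>g}q_i^{-1}$. Condition on the colours of the $n$ given points and of the $O(1+d)$ points where $\pi$ and $\pi^{b_g}$ differ. By recolouring these points we obtain a sample from $\Q(\cdot\mid\G,c_{\le b_g})$, while moving $R$ and each $U_j$ by $O(1+n+d)$. Successive applications of \eqref{local} show that $c$ is good with conditional probability $\ll(2+n+d)^C\prod_{i>g}q_i$. The power of $d$ is absorbed by reducing $\eta$.
\end{proof}

There are $O((2+x)^C)$ such chains with $d\le x$, so $\sum_\pi\exp(-\eta d^{1/3})\ll1$.

\subsection{Tuples of solutions}
Let $L$ be a large integer. Call a point \emph{small} if $t\le L$, and \emph{large} otherwise. The intervals $(T_j-L,T_j]$ are the \emph{zones} of depth $L$. The restriction of $c_{\le b_g}$ to the large points is the \emph{node} of $c$ at generation $g$. The nodes form a tree, whose \emph{leaves} are at generation $r$.

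We consider several \emph{copies} of the problem, all using the same $\Pi$. In the \emph{exact} copy $\iota\in\{1,\dots,n\}$, the target $\mathbf y$ is multiplied by $\exp(\iota e^{-2T_1/3})$. In each of two \emph{noisy} copies the target is $\mathbf y$, but for $j\in G_g$ we add $\eps y_j\upsilon$ to $\Sigma_j(c)$. Here $\log(1/\eps)$ is a large integer, and $\upsilon$ has a fixed continuous density $\varphi$ supported on $[-1,1]$. There is one independent $\upsilon$ for each noisy copy, each node of generation $g$ and each $j\in G_g$.

Let $c^1,\dots,c^J$ be good colourings, each assigned to a copy. A list $(j_1,\dots,j_J)$ of colours is a \emph{compatible pattern} if $\min\{j_i,b_g+1\}=\min\{j_{i'},b_g+1\}$ whenever $c^i$ and $c^{i'}$ have the same copy and the same node at generation $g$. Call the tuple \emph{generic} if in each zone every compatible pattern of available colours occurs at least $\eta_0^JL$ times. Here $\eta_0>0$ is a small constant.

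A \emph{rival} of $c$ is a partial colouring $\tilde c_{\le b_g}$, for some $g$ and some good $\tilde c$, that has the same node as $c$ and whose first $b_g$ sums are within $\operatorname{diam}\W$ of those of $c$. Call $c$ \emph{$M$-isolated} if it has at most $M$ rivals. This depends on the positions of the small points only.

\begin{lemma}\label{moments}
The following hold uniformly in $\eps$ and in the choice of copies.

{\rm(a)} The expected number of $J$-tuples of good solutions is $O_J(1)$, uniformly in $L$.

{\rm(b)} The expected number of those that are not generic tends to $0$ as $L\to\infty$.

{\rm(c)} The expected number of good solutions that are not $M$-isolated is $O(1/M)$, uniformly in $L$.

Part {\rm(a)} also holds for the original problem.
\end{lemma}

\begin{proof}
(a) The sums $\Sigma_j(c^i)$ are linear forms with coefficients $0$ and $1$ in independent variables, namely the sizes and the noises. We view them as the rows of a matrix. Give each size, as its time $t$, the upper endpoint of its cell, and give each noise the time $T_j-\log(1/\eps)$. A variable of time $t$ lies in a unit interval with probability $O(e^{-t})$. Choose a basis of columns greedily in order of decreasing time, and condition on the other variables. It follows that the tuple consists of solutions with probability
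\[
\ll_J\exp\Bigl(-\int_0^{T_k}\operatorname{rank}_t\,dt\Bigr),
\]
where $\operatorname{rank}_t$ is the rank of the columns of time at least $t$.

We add the colourings one at a time. For a new colouring $c$, let $E_t$ be the space of $f\in\R^k$ such that, on these columns, the combination of its rows with coefficients $f_j$ lies in the span of the earlier rows. Put $f_{k+1}=0$, and let $j,j'$ be in the same part of $\pi_t$ if $f_j=f_{j'}$ for all $f\in E_t$. The spaces $E_t$ increase with $t$ and contain the $j$-th basis vector for $t>T_j$. So $\pi$ is a chain. The rank increases by $k-\dim E_t\ge k+1-\#\pi_t$, and the integral of the last quantity is $|\pi|$.

Two points of time at least $t$ with the same earlier colours have their new colours in the same part of $\pi_t$. So $\pi$ and the earlier colourings leave $O_J(1)$ possibilities for the $\pi$-image of $c$. By Lemma~\ref{counting}, the sum of $e^{-|\pi|}$ over all good $c$ is $O_J(1)$. This proves (a).

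(b) The empty tuple is generic, since every $\lambda_j$ with $j\le k$ exceeds $1$. So it suffices to show that the sum over $c$ is small when the earlier tuple is generic and the extended one is not. Chains with $d>\sqrt L$ contribute $o(1)$. For the others, $E_t\subset\R^{b_g}\times\{0\}$ when $\sqrt L<t\le L+1$. If the inclusion is strict at $t=L+1$, it is strict throughout this range, and we gain a factor $e^{-L+\sqrt L}$. So we may assume that, away from the small points, the first $b_g$ rows of $c$ lie in the span of the earlier rows.

Suppose that $g\ge1$, and index the distinct earlier rows by copy, node and colour. All colours are available in the first zone. For each row there is a compatible pattern on which only that row equals $1$: give its colour to the colourings descending from its node, and give $k+1$ to the rest. Similarly, for two rows whose nodes are not on a common branch of the same copy, there is a pattern on which just these two equal $1$. The new rows take the values $0$ and $1$ and have disjoint supports. Hence they are sums of disjoint sets of rows of a single earlier colouring $c^i$.

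A good colouring uses colour $j$ near $T_j$ and never above it. By \eqref{gap}, only the first $b_g$ rows of $c^i$ can occur. So the new rows are a permutation of these that preserves the $T_j$, and by (i) it is the identity. Comparing noise columns, we see that $c$ and $c^i$ lie in the same noisy copy or are both exact. Different exact copies are impossible, since their targets are $\gg e^{T_1/3}$ apart while the first sums differ by $O_L(1)$. Thus $c$ and $c^i$ have the same copy and the same node at generation $g$.

Now let $g\ge0$ and condition on the $\pi$-image. Apart from $O(\sqrt L)$ points, those with colour exceeding $b_g$ receive the available colours exceeding $b_g$ independently, with probabilities bounded below. So, with probability $1-O_J(e^{-\eta_JL})$, each earlier pattern has each compatible extension at least the required number of times in each zone. The exceptional event involves $O(L)$ points, and the last part of Lemma~\ref{counting} applies.

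(c) Fix a good $c$. Apply the rank argument to the forms $\Sigma_j(\tilde c)-\Sigma_j(c)$, $j\le b_g$, with $E_t$ their space of relations. Define $\pi$ as before, keeping the colours exceeding $b_g$ together while they are available. Then $t_j\le L$ for $j\le b_g$, and $\tilde c$ has the same $\pi$-image as $c$. It gives a rival with probability $\ll\exp(-\sum_{j\le b_g}t_j)$. The number of possible $\tilde c_{\le b_g}$ times this exponential is at most the largest value of $\exp(H(\pi,\tilde c)-U_k+U_{b_g})$. By \eqref{Hbound}, the expected number of rivals is therefore $O(1)$. Now \eqref{hit} remains valid given the small points, and there are $O(y_1\cdots y_k)$ good colourings. Markov's inequality completes the proof.
\end{proof}

\subsection{Comparison with a random tree}
Let $L'$ be an integer, and let $\Sigma_j'$ be the part of $\Sigma_j$ coming from $(T_j-L',T_j]$. Put
\[
\psi_g=\prod_{j\in G_g}\eps^{-1}\varphi\bigl((1-\Sigma_j'/y_j)/\eps\bigr).
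\]
In the \emph{tree model}, given $\Pi$, each node of generation $g$ independently either dies or receives a vector $\mathbf x_g\in\R^{G_g}$. This vector has the constant density $\psi_g\prod_{j\in G_g}y_j^{-1}$ on a sufficiently large fixed box. A colouring is a \emph{tree solution} if none of its nodes dies and $(\mathbf x_1,\dots,\mathbf x_r)$, minus the sums of its small points, lies in $\W$.

\begin{prop}\label{compare}
For each $\epsilon_0>0$ there are $L,\eps,L'$ and a fixed function $0\le\varpi'\le K^C$ of the configuration in the last zone of depth $L'$, such that
\[
\bigl|\E[\varpi\one(\text{a good solution exists})\mid\G]-\E[\varpi'\one(\text{a good tree solution exists})\mid\G]\bigr|\le\epsilon_0.
\]
\end{prop}

\begin{proof}
If $a_{k+1}=a_k$, obtain $\varpi'$ from $\varpi$ by dropping $\tau$, $\mathfrak s$, the shorter sides and all points below a large fixed depth, and truncating at $K^C$. The largest size divided by $y_k$ has a bounded density, so $\varpi'$ is close to $\varpi$ in mean. Otherwise take $\varpi'=1$. We choose the parameters in the order $M,J,n,L,\eps,L'$. Let $Y_\iota$ be the number of leaves of $M$-isolated good solutions in the exact copy $\iota$, and let $Y^*,Y^{**}$ be the same numbers in the noisy copies. By Lemma~\ref{moments}(c), insisting on isolation changes all probabilities by $O(1/M)$.

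\emph{Step 1: the exact copies.} Shift all points in the cells above $T_1/2$ by $\iota e^{-2T_1/3}$. This changes their law by $o(1)$ in total variation and $\varpi'$ by $o(1)$ in mean. It multiplies each sum by $\exp(\iota e^{-2T_1/3})$, up to $o(1)$. The probability that a good colouring lands within $o(1)$ of the boundary of $\W$ is $o(1)$. So every exact copy has the same weighted probability of a good solution as the original problem, up to $o(1)$.

\emph{Step 2: mixed moments.} We claim that for fixed $i$ and any two different copies, $\E\binom Yi\binom{Y'}i$ is independent of the copies, up to an error that tends to $0$ as $T\to\infty$, then $\eps\to0$, then $L\to\infty$.

By Lemma~\ref{moments}(b), we may restrict to generic tuples of leaves, and these do not depend on the copies. Fix one. Condition on the noise and on the positions outside the zones of depth $L$. The tuple is counted when the vector of targets minus distinct rows, summed over large points and noise, lies in a certain set. That set is bounded in terms of $L$ and does not depend on the copies.

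Divide each row of colour $j$ by $y_j$. By genericity, each row has at least two points in the zone at $T_j$ that lie in no other row. So the joint density of the contributions of a zone to its own rows is a convolution with a continuous compactly supported density. It is therefore uniformly continuous, and it belongs to a finite family depending on $i$ and $L$. Lower zones contribute $o(1)$ to these rows. A change of copies moves the argument of each density by $O(\eps)+o(1)$. So it changes the probability by $o(1)$ times the product of $y_j^{-1}$ over the rows, where $o(1)\to0$ as $T\to\infty$ and $\eps\to0$. These products sum to $O_{i,L}(1)$, by Lemma~\ref{counting} for the chains $\pi^{b_g}$. The claim follows.

Put $m_i=\E[\binom{Y^*}i\mid\Pi]$, so that $\E m_i^2=\E\binom{Y^*}i\binom{Y^{**}}i$. Expanding the square and using Lemma~\ref{moments}(a) on the diagonal, we get
\begin{equation}\label{L2}
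\E\Bigl(\frac1n\sum_{\iota\le n}\binom{Y_\iota}i-m_i\Bigr)^2\ll_i\frac1n+o(1).
\end{equation}

\emph{Step 3: growth of $m_i$.} Say that $c_{\le b_g}$ \emph{hits} if its first $b_g$ noisy sums are compatible with being a solution. We claim that there is a function $D$ of $\Pi$, with $\E D\ll1$ uniformly in $L$ and $\eps$, such that every $c_{\le b_{g-1}}$ has on average at most $D$ extensions $c_{\le b_g}$ that hit and come from good colourings.

For $g=1$ we may use this average itself, by \eqref{count}, \eqref{hit} and \eqref{local}. For $g\ge2$, use \eqref{count} for the extension, and apply \eqref{local} after conditioning on the colours in the top quarter of each block. The average is then bounded by a constant times the $\Q$-mean, given $\Pi$, of
\[
\prod_{j\in G_g}\eps^{-1}\one\bigl(|\Sigma_j''/y_j-1|\le3\eps,\text{ and colour $j$ occurs above }T_j-C\bigr).
\]
Here $\Sigma_j''$ is the part of $\Sigma_j$ from the top quarter of the block ending at $T_j$. By \eqref{gap} this does not depend on $c_{\le b_{g-1}}$, and its expectation is $O(1)$. The claim follows.

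Call a node \emph{live} if it comes from a good $M$-isolated $c$ for which $c_{\le b_g}$ hits. At most $M$ restrictions of good colourings with that node can hit. So, given $\Pi$ and the earlier generations, its children are live independently, with total mean at most $MD$. Iterating the inequality $1+p(z-1)\le e^{p(z-1)}$ gives $\E[3^{Y^*}\mid\Pi]\le C(MD)$, for some increasing function $C(\cdot)$. Hence $m_J\le2^{-J}C(MD)$.

\emph{Step 4.} Bonferroni's inequalities state that
\[
\Bigl|\one(Y>0)-\sum_{1\le i<J}(-1)^{i-1}\binom Yi\Bigr|\le\binom YJ.
\]
By Step 3 we can choose $J$ so that $m_J$ is small with high probability. Then \eqref{L2} shows that $n^{-1}\sum_\iota\one(Y_\iota>0)$ is close to $\PP(Y^*>0\mid\Pi)$ in probability, and so in mean. Together with Step 1, this proves the proposition with a noisy copy in place of the tree model.

In a noisy copy, give each node the vector of targets minus its noisy sums over large points. Given $\Pi$, these vectors are independent. On a fixed box their densities are $(\psi_g+o(1))\prod_{j\in G_g}y_j^{-1}$, as $T\to\infty$ and then $L'\to\infty$. There are $O(y_1\cdots y_{b_g})$ nodes of good colourings at generation $g$. So, coupling node by node, the two models have the same good solutions with probability $1-o(1)$.
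\end{proof}

\section{Completion of the proof}\label{send}

The tree model obeys \eqref{hit} by the same proof, uniformly in $L,\eps,L'$. We may also make $\varpi'$ vanish when $(0,L]$ or a zone of depth $L'$ has too many points for a $K$-good colouring to exist. By Propositions~\ref{upper} and~\ref{compare} and Remark~\ref{other}, the ratio $\mathcal I/\M$ is then approximated arbitrarily well by
\begin{equation}\label{goal}
\M^{-1}\E\bigl[\varpi'\one(\text{a $K$-admissible tree solution exists})\bigr],
\end{equation}
with all parameters fixed. We show that \eqref{goal} converges. The bounds below are uniform in the boundedly many points of $(0,L]$ and of the zones. By dominated convergence we may therefore fix these points, relative to the marks.

When the $\psi_g$ do not vanish, condition (i) is decided in the zones, and we absorb it into them. The small points affect (iii), and also the end $t\le L$ of (ii) when $\nu=1$, only by moving a threshold of size $\asymp T^{1/3}$ by $O(1)$. This has no effect on the limits below, and we ignore it.

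\subsection{The torus}\label{storus}
Let $n_j$ be the number of large points in $(T_{j-1},T_j]$. Let $\mathbf n$ list these numbers over the blocks, and put $\hat{\mathbf n}=(\mathbf n-\Q[\mathbf n])/\sqrt T$. Let $u_j$ be the number of large points $t\le T_j$ with $c(t)>j$, so that $u_0=0$. With $\beta_g=\log\lambda_{b_g+1}$, define
\[
z_g=\beta_gu_{b_g}+\sum_{b_g<j\le k}(n_j\log\lambda_j-\theta_jT_j)-\frac{\log T}2\sum_{g<i<r}\vartheta_i\qquad(0\le g\le r).
\]
Then $z_r=0$. Computing the $S_j$ with the large points only, the telescoping behind \eqref{RN} gives
\begin{equation}\label{tele}
\exp\Bigl(\sum_{j\in G_g}S_j\Bigr)=T^{\one(g<r)/2}e^{(z_{g-1}-z_g)/\vartheta_g}.
\end{equation}
The \emph{phases} $\chi_g=z_g\bmod\beta_g$, $1\le g<r$, do not depend on the colouring. In the group $\R\times\prod_{g<r}\R/\beta_g\mathbb Z$ we have
\[
(z_0,\chi_1,\dots,\chi_{r-1})=\chi(\mathbf n)-\phi_0(T,\log T),
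\]
with homomorphisms $\chi$ and $\phi_0$. Let $\Gamma$ be the closure of the image of the integer lattice under $\chi$. The quotient $\mathbb T$ by $\Gamma$ is a torus, and we set $\phi=\phi_0\bmod\Gamma$.

A character of $\mathbb T$ has the form $\exp(2\pi i(\xi z_0+\sum_gm_g\chi_g/\beta_g))$ with integers $m_g$. Put $\xi_g=\xi+\sum_{i<g}m_i/\beta_i$. Triviality on $\Gamma$ means that $\xi_g\log\lambda_j\in\mathbb Z$ for all $j\in G_g$ with $a_j>a_{j-1}$. By \eqref{gap}, it also gives $\xi_g\beta_g=\xi_{g+1}\beta_g-m_g\in\mathbb Z$ for $g<r$. Under the condition of Theorem~\ref{main}, all $\xi_g$ therefore vanish, so $\mathbb T$ is trivial and $\Phi$, $\Phi^*$ are constant. When all $a_j=1$ we have $z_0=\theta(n_1\log(k+1)-kT)$, which gives the period in Corollary~\ref{cor}.

\subsection{The generations after the first}
Fix a bounded measurable set $\mathcal L\subset\R^k$. For a node of generation $g\ge1$ and vectors $\mathbf x_1,\dots,\mathbf x_g$, let $\Psi_g$ be the probability, given $\Pi$, that some leaf below it satisfies the remaining conditions (iii) and has $(\mathbf x_1,\dots,\mathbf x_r)\in\mathcal L$. Thus $\Psi_r=\one_{\mathcal L}$. The children of a node succeed independently, each with probability $o(1)$. By \eqref{count} and \eqref{tele},
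\begin{equation}\label{rec}
\begin{split}
\Psi_{g-1}&=1-\exp\bigl(-(1+o(1))e^{z_{g-1}/\vartheta_g}\Lambda_g\bigr),\\
\Lambda_g&=T^{\one(g<r)/2}\,\Q\Bigl[\psi_ge^{-z_g/\vartheta_g}\one_g\int\Psi_g\,d\mathbf x_g\Bigm|\Pi,c_{\le b_{g-1}}\Bigr],
\end{split}
\end{equation}
where $\one_g$ imposes (iii) for the critical indices in $G_g$.

We may assume that the middle half of each block has $\gg T$ points. Indeed, the opposite event has $\Q$-probability $O(e^{-\eta T})$, and on it the bounds below lose only a power of $T$. For $g<r$, each value of $z_g$ then has conditional probability $O(T^{-1/2})$. Since $\vartheta_g>\vartheta_{g+1}$, downward induction gives
\begin{equation}\label{dom}
\Lambda_g\ll1,\qquad\Psi_{g-1}\ll\min\{1,e^{z_{g-1}/\vartheta_g}\},
\end{equation}
and the sum over $z_g$ in $\Lambda_g$ converges geometrically.

Given the earlier choices, $u_j$ is binomial with parameters $u_{j-1}+n_j$ and $1-p_j$. Suppose that $\hat{\mathbf n}$ is bounded and that $z_0,\dots,z_g=O(\log T)$. Then $U_{b_i}=O(\log T)$ for $i\le g$. Since the levels are tight, each $(u_{b_i}-\Q[u_{b_i}])/\sqrt T$ with $i\le g$, $i<r$, is a fixed linear function of $\hat{\mathbf n}$, up to $o(1)$. Apply the local limit theorem for the binomial distribution to each $j\in G_g$. The probability that $z_g$ takes a given possible value and that $\one_g=1$ is
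\[
T^{-\one(g<r)/2}\bigl(f_g(\hat{\mathbf n})+o(1)\bigr),
\]
even given the colours in the zones. The function $f_g$ is a Gaussian integral. It is continuous and positive, because a critical $U_j$ depends only on $\mathbf n,u_1,\dots,u_j$, and its coefficient of $u_j$ is $\log(p_j/(1-p_j))\ne0$. Hence
\begin{equation}\label{Lam}
\Lambda_g=f_g(\hat{\mathbf n})\,\Q[\psi_g\mid\Pi]\sum_{z_g\equiv\chi_g}e^{-z_g/\vartheta_g}\int\Psi_g\,d\mathbf x_g+o(1),
\end{equation}
where for $g=r$ the only term is $z_r=0$. By induction and \eqref{dom}, $\Psi_1$ is asymptotically a function of $\mathbf x_1$, $z_1$, $\hat{\mathbf n}$ and the phases, continuous in all but the first. So
\[
\mathcal S(\mathcal L)=\sum_{z_1\equiv\chi_1}e^{-z_1/\theta}\int\Psi_1\,d\mathbf x_1
\]
is, up to $o(1)$, a bounded continuous function of $\hat{\mathbf n}$ and the phases. It increases with $\mathcal L$, and it is positive if $\mathcal L$ has positive volume.

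\subsection{The first generation}
Formula \eqref{rec} holds at the root once (ii) is included in $\Lambda_1$. By \eqref{RN}, it remains to prove the convergence of
\begin{equation}\label{root}
T^{1/2+\nu\gamma}\,\Q\bigl[e^{-z_0}\bigl(1-\exp(-e^{z_0/\theta}\Lambda_1)\bigr)\bigr].
\end{equation}
Call the $\nu$ parts of the first block with $s\le\lfloor T_1/4\rfloor$ the \emph{ends}. If $Y\ge0$ depends only on the points in the ends, summing over $z_0$ gives
\begin{equation}\label{stable}
T^{1/2}\Q\bigl[e^{-z_0}\min\{1,e^{z_0/\theta}Y\}\bigr]\ll\Q[Y^\theta].
\end{equation}
We gain a factor tending to $0$ as $A\to\infty$ if some count outside the ends must deviate from its mean by $A\sqrt T$. We now write $\Lambda_1=m\,\Xi$, with $m$ determined by the ends and $\Xi$ bounded.

If $\nu=0$, let $\mathcal L$ be the union of the translates of $\W$ by the sums of all colourings of the small points. Then \eqref{Lam} applies with $g=1$, and we take $m=1$.

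If $\nu=1$, take the same $\mathcal L$. Start the walk at $s=L'$ from its distribution on survival, weighted by the factor of $\psi_1$ that belongs to the first zone. Let $\mu'$ be the measure of Lemma~\ref{walk}(c) at time $\lfloor T_1/4\rfloor$, and let $m=|\mu'|$. Given $c_{\le j_0}$, the argument for \eqref{Lam} evaluates the rest of $\Lambda_1$ as a bounded continuous function of $\hat{\mathbf n}$, the phases and $U_{j_0}/\sqrt T$. By Donsker's theorem for the colours, $\Xi$ is asymptotically the integral of this function over the positive paths of a Brownian motion started from $\bar\mu'$ and shifted by the rescaled counting path of $\Pi$.

If $\nu=2$, define $\mu'$ in the same way. Let $h_1>h_2>\cdots$ be the values of $R(L)$ for the colourings of the small points that obey (ii). Form $\mathcal L_i$ as above from those with $R(L)\ge h_i$, and let $\mathcal L_0=\emptyset$. A node of the first generation must use the largest $\mathcal L_i$ for which its walk, started from $h_i$, obeys (ii). By partial summation, we may start the lower walk from
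\[
\sum_i\bigl(\mathcal S(\mathcal L_i)-\mathcal S(\mathcal L_{i-1})\bigr)\delta_{h_i},
\]
since the probability computed in the next paragraph is asymptotically the same for all bounded $z_1$. These coefficients are non-negative. By \eqref{stable} and Lemma~\ref{walk}, we may assume that $\hat{\mathbf n}$ is bounded, and changing the coefficients by $\epsilon$ changes \eqref{root} by $O(\epsilon^\theta)$. So, after inserting a continuous partition of unity in $\hat{\mathbf n}$ and the phases, we may take them to be constant. Let $\mu$ be the resulting measure of Lemma~\ref{walk}(c), and put $m=|\mu||\mu'|$.

Between the ends, the path $-U(t)$ must stay above a barrier of size $O(T^{1/3})$. As $U_{b_1}=O(\log T)$ when $z_0,z_1=O(\log T)$, its rescaled endpoints are the positions $x$ and $x'$ of the two walks, up to $o(1)$. If $r>1$, the value of $z_1$ prescribes how many of the intermediate points have colour exceeding $j_0$. This has probability asymptotic to $T^{-1/2}$ times a Gaussian density. Given that number, the colours are sampled without replacement. So the rescaled path converges to the segment from $x$ to $x'$, plus a multiple of the counting bridge of $\Pi$, plus an independent Brownian bridge. Then $\Xi$ is asymptotically the Gaussian density times the probability that this path is positive, integrated against $\bar\mu\otimes\bar\mu'$. If $r=1$, the density and the independent bridge are absent.

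In all three cases we may discard $m<T^{-C}$, by \eqref{stable}. With $z=z_0+\theta\log m$, the expression \eqref{root} becomes
\begin{equation}\label{last}
\Q\Bigl[T^{\nu\gamma}m^\theta\cdot T^{1/2}e^{-z}\bigl(1-\exp(-e^{z/\theta}\Xi)\bigr)\Bigr].
\end{equation}
We may restrict to bounded $z$ and $\hat{\mathbf n}$, and then $z_0=O(\log T)$, as was assumed. The factor $\Xi$ is asymptotically a bounded function of the normalized measures and counts of the ends, of $\hat{\mathbf n}$, of the phases, and of the rescaled counting bridge in the rest of the first block. Given the counts, that bridge converges to a Brownian bridge. The function is continuous at almost every such bridge, since the minima involved equal $0$ with probability zero.

Condition on the ends. Suppose that their rescaled counts converge, and that so do $\phi(T,\log T)$ and the image of $(\theta\log m,0,\dots,0)$ in $\mathbb T$. We claim that $\sqrt T$ times the law of $(z,\chi_1,\dots,\chi_{r-1},\hat{\mathbf n})$ converges vaguely. These measures are locally bounded. Poisson probabilities are asymptotically unchanged by unit shifts of $\mathbf n$, so every limit point is invariant under $\Gamma$. It is also supported on one specified coset of $\Gamma$. It is therefore the product of Haar measure on that coset and a measure in $\hat{\mathbf n}$. To identify the latter, integrate over $|z|\le A$ and sum over $n_1$ first. The local limit theorem gives $2A/\log\lambda_1+O(1)$ times a fixed Gaussian measure on the hyperplane $\sum\hat n_j\log\lambda_j=0$. Letting $A\to\infty$ determines the limit point, which proves the claim.

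Finally, under the weight $T^{\nu\gamma}m^\theta$, the data of the ends that we have used converge in law, by Lemma~\ref{walk}(c) and the independence of the ends. Hence \eqref{last} converges whenever $\phi(T,\log T)$ does. This proves the convergence in Proposition~\ref{model}(b).

\subsection{Positivity}
Apply the preceding computation with $L=L'=0$ and $\psi_g=\varpi'=1$, and without (i). All the factors are positive on a set of positive measure when $K$ is large, by the last claim of Lemma~\ref{walk}(c). So \eqref{goal} has a positive limit, which can only increase with $K$. By Remark~\ref{other}, for some fixed $K$ a tree solution that is $K$-good apart from (i) exists with probability $\gg\M$. By the union bound and \eqref{first}, such colourings have $\hQ$-measure $\gg1$.

Take $L''$ large in terms of $K$. Delete all points in the zones of depth $L''$. For each $j\le k$, insert two points of colour $j$ in the cell just below $T_j$, in an order satisfying (i). The inserted configuration has $\Q$-probability $\gg1$, and $d\hQ/d\Q$ changes by a bounded factor. We obtain a set $E$ of $K'$-good colourings, for some fixed $K'$, with $\hQ(E)\gg1$.

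For $c\in E$, the points below the zone at $T_j$ have total size at most $y_j/10$. The sum of the two inserted sizes has density $\gg1/y_j$ on $[0.8y_j,y_j]$. So $c$ is a solution with probability $\gg1/(y_1\cdots y_k)$, given $\G$. In that event $\varpi\gg1$: if $a_{k+1}=a_k$, then $0.8y_k\le\log P\ll y_k$, while no size exceeds $(1-1/e)y_k+O(1)$.

Let $Y$ count the solutions in $E$. Then $\E Y\gg\M$ by \eqref{first}, and $\E Y^2\ll\M$ by Lemma~\ref{moments}(a) and Proposition~\ref{upper}. The Cauchy--Schwarz inequality gives $\mathcal I\gg\PP(Y>0)\gg\M$.

We have used only that $\W$ is a symmetric finite union of polytopes of positive volume in $[0,V]^k$, so the proof covers cubes as well as simplices. This completes the proof of Proposition~\ref{model}, and hence of Theorems~\ref{main} and~\ref{mainH}.\qed

\end{document}
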